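\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cC}{\mathcal{C}_0}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\er}{\mathfrak{e}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{The}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Ass}[Def]{Assumption}

\begin{document}

\begin{center}
{\Large Hydrodynamics beyond shocks and convergence to product measures for non-attractive particle systems in dimension two and higher}

\bigskip
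Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider finite range conservative particle systems on $\{0,\dots,N\}^{\Z^d}$, $d\geq 2$, that have a homogeneous stationary product measure. The rates need not be monotone. Assuming that the mean current in each direction is a convex or concave function of the density, we prove the Euler hydrodynamic limit for all times. The system is in local equilibrium and its density is the Kruzhkov entropy solution, also after shocks have formed. No viscosity is added to the dynamics, and the initial configurations may be deterministic.

As a consequence, every translation invariant ergodic initial law converges to the product measure with the same density.

The proof rests on a local entropy inequality that is accurate on the diffusive scale in the directions orthogonal to the drift, and on a weight that turns this one inequality into all of Kruzhkov's inequalities.
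\end{abstract}

\section{Introduction}

Exclusion, zero range and misanthrope processes have stationary product measures indexed by the particle density \cite{Cocozza,KL}. Kraaij \cite{Kraaij} identified the stationary product measures for a general class of such systems and gave criteria for their ergodicity, without assuming that the rates are monotone. The physical interest of these measures comes from the principle of local equilibrium. At times of order $n$, a system started far from equilibrium should look like one of the product measures near most sites. The density of that measure should vary on the scale $n$ according to the entropy solution of a conservation law.

For attractive systems this is the theorem of Rezakhanlou \cite{Reza}, which holds in every dimension. See also \cite{Landim,Kosygina} and, for one dimensional models, \cite{BGRS,SSS}. These results rely on an order preserving coupling. Two methods in the literature do without it. Yau's relative entropy method \cite{Yau} works in every dimension but stops at the first shock. The compensated compactness method of Fritz and coauthors \cite{FT,FN} goes through shocks, but it is one dimensional and it changes the model: the symmetric part of the generator is accelerated by a factor much larger than $\sqrt n$.

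\bigskip

We prove the hydrodynamic limit for all times in every dimension $d\geq2$, with fixed rates and without attractiveness, under a convexity assumption on the current.

Without a coupling, only the thermodynamic entropy is available. For a conservation law with convex flux in one space variable, one entropy inequality selects the right weak solution, by a theorem of Panov \cite{Panov}, see also \cite{DOW}. This does not suffice here. We do not know beforehand that the limit is a weak solution, and the equation has no regularising effect in the directions orthogonal to the drift. In those directions particles diffuse over distances $\sqrt n$. Variations of the density on that scale are invisible on the scale $n$, but they would affect the evolution at leading order. We must show that they are not created.

\bigskip

In section \ref{sec:u} we study the law of the system conditioned on its coarse-grained past, using the entropy production method of \cite{GPV}. In section \ref{sec:entropy} we prove a local entropy inequality whose weight may depend on that past. The entropy balance of a finite region goes back to Holley and Stroock \cite{HS}, and its link with the macroscopic entropy inequality to the work of Jensen and Varadhan, see \cite{Var}. Our weighted entropy is the Lov\'asz extension \cite{Lovasz} of the entropy of marginals.

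In section \ref{sec:proof} we choose the weight and prove the theorems. Weighted relative entropies are used for the stability of shocks in \cite{KV}, and the coercive quantity that our weight produces is the one known from \cite{Tartar,DOW,GP}. The proof ends, like that of \cite{Reza}, with DiPerna's uniqueness theorem. Section \ref{sec:examples} contains examples.

\subsection{Setting}

Let $d\geq2$ and $W=\{0,\dots,N\}$. For $\eta\in W^{\Z^d}$ put $\eta^{x,y}=\eta-\delta_x+\delta_y$ and $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$. The generator is
\[
L=\sum_xL_x,\qquad L_xf(\eta)=\sum_y r(x,y,\eta)\nabla_{x,y}f(\eta),
\]
where $r\geq0$ and $r(x,y,\eta)=0$ if $\eta_x=0$ or $\eta_y=N$. The translate to $x$ of a local function $h$ is written $h_x$.

\begin{Ass}\label{ass:range}
The rates are translation invariant. The functions $r(0,y,\cdot)$ are local, and only finitely many of them are nonzero.
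\end{Ass}

\begin{Ass}\label{ass:irr}
If $|x-y|=1$, $\eta_x>0$ and $\eta_y<N$, then $\eta$ can be changed into $\eta^{x,y}$ by jumps within a fixed distance of $x$, each of which has positive rate or is the reverse of a jump with positive rate.
\end{Ass}

\begin{Ass}\label{ass:prod}
There is a stationary homogeneous product measure $\nu$ whose marginal gives positive mass to every point of $W$.
\end{Ass}

For $\beta\in\R$ let $\nu^\beta$ be the product measure with marginal proportional to $e^{\beta k}\nu(\eta_0=k)$, and let $\rho^\beta$ be its density. We write $\nu_\rho$, $\rho\in[0,N]$, for the same family indexed by the density, with the two point masses added. Let $s(\rho)$ be the relative entropy of the one site marginal of $\nu_\rho$ with respect to that of $\nu$. Then $s'(\rho^\beta)=\beta$, and $1/s''(\rho)$ is comparable to $\sigma(\rho):=\rho(N-\rho)$. The current is $j(\eta)=\sum_y y\,r(0,y,\eta)$.

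\begin{Ass}\label{ass:convex}
The function $\rho\mapsto\nu_\rho(j)$ is not identically zero, and for every $z\in\R^d$ the function $z\cdot\nu_\rho(j)$ is convex or concave.
\end{Ass}

This forces the second derivatives of $\nu_\rho(j)$ to lie on one ray. Since $\nu_0(j)=\nu_N(j)=0$, the assumption says that
\[
\nu_\rho(j)=mF(\rho),\qquad |m|=1,\quad F\text{ convex and not affine}.
\]
The direction $m$ may be irrational. The four assumptions are in force in sections 1 to \ref{sec:proof}.

For the product type systems of \cite{Kraaij} we have $r(x,y,\eta)=p(y-x)b(\eta_x,\eta_y)$, and the mean current is $\nu_\rho(b)\sum_yyp(y)$. So our results apply when $W$ is finite, $p$ is finite range and irreducible with nonzero mean, $b$ is as in proposition 1.15(b) of \cite{Kraaij}, and $\nu_\rho(b)$ is concave.

\subsection{Main results}

We run the process $\eta(t)$ on the torus $(\Z/n\Z)^d$ and write $\T^d=(\R/\Z)^d$. Consider the tubes
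\[
C_n(\varepsilon)=\{y\in\R^d:\ |y\cdot m|\leq\varepsilon n,\ |y-(y\cdot m)m|\leq\varepsilon\sqrt n\}.
\]

\begin{Def}\label{def:profile}
The initial laws have profile $\rho_0:\T^d\to[0,N]$ if for every $\varepsilon>0$
\[
\lim_{n\to\infty}\frac1{n^d}\int_{n\T^d}\E\left|\frac1{|C_n(\varepsilon)|}\int_{\xi+C_n(\varepsilon)}\big(\eta_{\lfloor y\rfloor}(0)-\rho_0(y/n)\big)\dd y\right|\dd\xi=0 .
\]
\end{Def}

This holds for product measures with slowly varying density. It also holds for any configurations, random or not, whose averages over cubes of some side $o(\sqrt n)$ converge to $\rho_0$ in $L^1$.

Let $\rho\in C([0,\infty);L^1(\T^d))$ be the entropy solution \cite{Kruzhkov} of
\begin{equation}\label{eq:pde}
\partial_t\rho+m\cdot\nabla F(\rho)=0,\qquad\rho(0,\cdot)=\rho_0 .
\end{equation}
We write $H(\mu)$ for the relative entropy of $\mu$ with respect to $\nu$, and $H_\Lambda(\mu)$ for that of the marginals on $\Lambda$.

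\begin{The}\label{the:hydro}
Suppose that the initial laws have a measurable profile $\rho_0$, and let $t_n\to t>0$. For every local function $h$ and every $\varphi\in C(\T^d)$,
\[
\frac1{n^d}\sum_x\varphi(x/n)\,h_x(\eta(nt_n))\longrightarrow\int_{\T^d}\varphi(x)\,\nu_{\rho(t,x)}(h)\dd x\quad\text{in probability}.
\]
Furthermore $n^{-d}H(\text{law of }\eta(nt_n))\to\int s(\rho(t,x))\dd x$.
\end{The}

The second result concerns the process on $\Z^d$.

\begin{The}\label{the:conv}
Let $\mu$ be a translation invariant probability measure on $W^{\Z^d}$, and let $\bar\rho(\eta)$ be the spatial density of $\eta$. Started from $\mu$, the law of $\eta(t)$ converges weakly to $\int\nu_{\bar\rho(\eta)}\,\mu(\mathrm d\eta)$ as $t\to\infty$. In particular, if $\mu$ is ergodic under translations with density $\rho$, the limit is $\nu_\rho$.
\end{The}

For one dimensional exclusion processes, results of this kind are due to Mountford \cite{Mountford} and Bahadoran and Mountford \cite{BM}.

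\medskip

\textit{Remark.} Assumption \ref{ass:convex} cannot be dropped from theorem \ref{the:hydro}, and the radius of the tubes cannot be taken of larger order than $\sqrt n$. See section \ref{sec:examples}. We do not treat unbounded occupation numbers or $d=1$.

\subsection{An entropy inequality for the coarse-grained density}

Fix $T>0$. For a random field $X$ on $[0,nT]\times n\T^d$ put
\[
\av X=\frac1{n^{d+1}}\,\E\int_0^{nT}\!\!\int_{n\T^d}X\dd\xi\dd t,\qquad\|X\|=\av{|X|^2}^{1/2},\qquad\partial=m\cdot\nabla .
\]
Constants $C,c_0>0$ do not depend on $n$. The letter $\omega$ stands for a bounded, increasing, concave function with $\omega(0+)=\omega(0)=0$. All three may change from line to line.

Let $\ell=n^{0.45}$ and $\tau=n^{0.44}$. Let $\Theta(\xi)=\prod_i(1-|\xi_i|)_+$, and let $K$ be the convolution of $\Theta$ with a fixed smooth compactly supported probability density dilated by $\ell$. Then $\sum_xK(\xi-x)=1$. Put
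\[
\eta^\ell(\xi)=\sum_xK(\xi-x)\eta_x .
\]
Let $Z(\eta)$ be the list of the numbers $\sum_x\eta_xe^{-2\pi ik\cdot x/n}$ for $k\in\Z^d$, $|k|_\infty\leq n^{0.56}$, with real and imaginary parts rounded down to multiples of $n^{-3}$. Define
\[
\cG_t=\sigma\big(Z(\eta(i\tau)):0\leq i\tau\leq t\big),\qquad\mu_t=\text{law of $\eta(t)$ given }\cG_t .
\]
Between multiples of $\tau$ the measure $\mu_t$ solves the forward equation of $L$. Put
\[
u_i=\frac1\tau\int_{i\tau}^{(i+1)\tau}\mu_t(\eta^\ell)\dd t,\qquad u_{-1}=u_0 .
\]
Let $\tilde u(t)$ go linearly from $u_{i-1}$ to $u_i$ on $[i\tau,(i+1)\tau]$, and set $u=(1-n^{-3})\tilde u+n^{-3}N/2$. The last step only serves to make $0<u<N$. Note that $|\nabla u|\leq C/\ell$.

We call a field \emph{predictable} if its restriction to each closed interval $[i\tau,(i+1)\tau]$ is $\cG_{i\tau}$-measurable and continuously differentiable in time. The field $u$ is predictable. The next two propositions hold for arbitrary initial laws.

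\begin{Prop}\label{prop:u}
\begin{enumerate}[(a)]
\item $\sup_{t,\xi}\E|u(t,\xi)-\eta^\ell(t,\xi)|\to0$. For every box $B$, the total variation distance between the marginals of $\mu_t$ and $\nu_{u(t,\xi)}$ on $\lfloor\xi\rfloor+B$ tends to zero in $\|\cdot\|$.
\item $\av{|\nabla u|^2\sigma(u)^{-1/2}}\leq C/n$.
\item $\partial_tu+\partial F(u)=\partial\er+\dv J$, where $\|\er\|\to0$ and $\|J\|^2\leq C/n$.
\end{enumerate}
\end{Prop}

Let $q$ be a primitive of $s'F'$.

\begin{Prop}\label{prop:entropy}
Let $w\geq0$, $V$ and $\beta$ be predictable fields such that $w$ and $V$ vanish at times $0$ and $nT$. Suppose that, with $\beta_0$ and $M$ independent of $n$,
\begin{gather*}
|\beta|\leq\beta_0,\qquad|\nabla^kw|+|\nabla^kV|+|\nabla^k\beta|\leq Mn^{-k/2}\quad(0\leq k\leq3),\\
|\partial w|+|\partial V|\leq M/n,\qquad\|\partial_tw\|+\|\partial_tV\|\leq M/n .
\end{gather*}
Then
\[
\av{s(u)\partial_tw+u\,\partial_tV+q(u)\partial w+F(u)\partial V}\geq-C\mathcal E-o(1/n),
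\]
where
\begin{multline*}
\mathcal E=\big(n^{-1/2}+\|\nabla\beta\|\big)\big\|\omega(|u-\rho^\beta|)\nabla w\big\|\\
+n^{-1/2}\|\beta\nabla w+\nabla V\|+\av{|\nabla\beta\wedge\nabla w|}.
\end{multline*}
Here $C$ and $\omega$ depend on the rates, $T$ and $\beta_0$, but not on $M$.
\end{Prop}

\section{Proof of proposition \ref{prop:u}}\label{sec:u}

Let $\cC$ be the space of local functions $h$ with $\nu^\beta(h)=0$ for all $\beta$. Comparing powers of $e^\beta$ shows that such an $h$ has $\nu$-mean zero given the number of particles in any finite set that contains its support. Let $L_x^*1$ be the local function such that $\nu(L_xf)=\nu(fL_x^*1)$ for all local $f$. Since jumps conserve particles, this identity also holds for every $\nu^\beta$.

\begin{Lem}\label{lem:algebra}
There are local functions $h_1,\dots,h_d$ with the following properties, where $\gamma=\sum_im_ih_i$.
\begin{enumerate}[(a)]
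\item $L_x^*1=\sum_i(h_{i,x+e_i}-h_{i,x})$. In particular $\nu$ is stationary on all large tori.
\item $h_i-m_i\gamma\in\cC$ and $\frac{\mathrm d}{\mathrm d\beta}\nu^\beta(h_i)=\sum_y\Cov_{\nu^\beta}(h_i,\eta_y)=m_iF(\rho^\beta)$.
\item The matrix $\mathfrak b-\mathfrak a$ is antisymmetric, where
\[
\mathfrak a_{ik}=\tfrac12\sum_zz_iz_k\,\nu^\beta(r(0,z,\cdot)),\qquad
\mathfrak b_{ik}=\sum_y\big(y_k+\tfrac12\delta_{ik}\big)\Cov_{\nu^\beta}(h_i,\eta_y).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Take an orthonormal basis for one site that contains the constant $1$, and expand $L_0^*1$ in the corresponding product basis of $L^2(\nu)$. Stationarity says that the coefficients sum to zero along every translation orbit. This gives (a). Normalise $h_i$ to vanish on the empty configuration.

Taking $f=\sum_yU(y)\eta_y$, summed over a large box, in $\nu^\beta(L_0f)=\nu^\beta(fL_0^*1)$ gives
\[
\sum_z\nu^\beta(r(0,z,\cdot))(U(z)-U(0))=\sum_{i,y}\Cov_{\nu^\beta}(h_i,\eta_y)(U(y+e_i)-U(y)).
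\]
Linear $U$ gives the formula in (b). So $\nu^\beta(h_i-m_i\gamma)$ is constant in $\beta$, and it tends to $0$ as $\beta\to-\infty$. The choice $U(y)=y_iy_k$ gives $2\mathfrak a_{ik}=\mathfrak b_{ik}+\mathfrak b_{ki}$.
\end{proof}

By (b) we can take $q(\rho)=s'(\rho)F(\rho)-\nu_\rho(\gamma)$.

For a law $\mu$ on the torus let $f=\mathrm d\mu/\mathrm d\nu$, and let $f_\Lambda$ be the density of its marginal on $\Lambda$. Put
\[
\mathsf d_x=\sum_{y:|y-x|=1}\nu\big(\mathbf 1_{\{\eta_x>0,\eta_y<N\}}(\nabla_{x,y}\sqrt f)^2\big)\leq C,\qquad\mathsf d(B)=\sum_{x\in B}\mathsf d_x .
\]
Let $\Pi_B$ be the conditional expectation under $\nu$ given the configuration outside $B$ and the number of particles in $B$.

\begin{Lem}\label{lem:dirichlet}
Let $B$ be a box and let $h\in\cC$ be supported in $B$. Constants in (b)--(d) depend on $B$ and $h$.
\begin{enumerate}[(a)]
\item Along the forward equation, $\frac{\mathrm d}{\mathrm dt}H(\mu)\leq-c_0\sum_x\mathsf d_x$.
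\item $\|\sqrt{f_\Lambda}-\Pi_B\sqrt{f_\Lambda}\|^2_{L^2(\nu)}\leq C\,\mathsf d(B)$ for every $\Lambda\supset B$.
\item $|\mu(h)|\leq C\,\mathsf d(B)^{1/2}$.
\item If $Y=\sum_xc_xh_x$, then $\mu(Y^2)\leq C\|c\|_1\big(\sum_x|c_x|\,\mathsf d(x+B)+\|c\|_\infty\big)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The derivative is at most $2\nu(\sqrt fL\sqrt f)=-\sum_{x,y}\nu(r(x,y,\cdot)(\nabla_{x,y}\sqrt f)^2)$. Now use assumption \ref{ass:irr}.

(b) Nearest neighbour jumps in $B$ connect all configurations on $B$ with a given number of particles. This proves the bound for $f$. The terms of $\mathsf d$ that belong to these jumps are convex in $f$, so they decrease on taking a marginal.

(c) This follows from (b) and $\nu(h(\Pi_B\sqrt f)^2)=0$.

(d) Let $Y^{(x)}$ be $Y$ without the terms whose support meets $x+B$. Then $|Y-Y^{(x)}|\leq C\|c\|_\infty$, and multiplication by $Y^{(x)}$ commutes with $\Pi_{x+B}$. As in (c),
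\[
|\mu(h_xY^{(x)})|\leq C\,\mathsf d(x+B)^{1/2}\mu\big((Y^{(x)})^2\big)^{1/2}.
\]
Hence $\mu(Y^2)\leq C\sum_x|c_x|\big(\mathsf d(x+B)^{1/2}\mu(Y^2)^{1/2}+\|c\|_\infty\big)$, and Cauchy--Schwarz gives the claim.
\end{proof}

We need two properties of the observations $Z$. First, if $Z(\eta)=Z(\hat\eta)$, then $\eta$ and $\hat\eta$ have the same number of particles, and
\begin{equation}\label{eq:obs}
\sup_\xi|\eta^\ell(\xi)-\hat\eta^\ell(\xi)|\leq Cn^{-3}.
\end{equation}
Indeed, the Fourier transform of $K$ at $2\pi k/n$ decays faster than any power of $\ell|k|/n$, and $\ell|k|/n\geq n^{0.01}$ for the unobserved $k$.

Second, let $\Lambda$ be a set that is known before time $i\tau$. The conditional mean of the jump of $H_\Lambda(\mu_t)$ at that time is the conditional mutual information of $\eta_\Lambda$ and $Z$. It is at most the logarithm of the number of values of $Z$, which is $O(n^{0.56d}\log n)$. Up to time $n(T+1)$ these bounds add up to
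\begin{equation}\label{eq:info}
O\big(n^{0.56(d+1)}\log n\big)=o(n^d),
\end{equation}
because $d\geq2$. Since $0\leq H\leq Cn^d$, lemma \ref{lem:dirichlet}(a) gives
\begin{equation}\label{eq:D}
\av{\mathsf d_{\lfloor\xi\rfloor}(\mu_t)}\leq C/n,
\end{equation}
also with $T+1$ in place of $T$. From now on $\mu=\mu_t$.

\begin{proof}[Proof of proposition \ref{prop:u}]
(a) A jump changes $\eta^\ell(\xi)$ by $O(\ell^{-d-1})$, and only $O(\ell^d)$ sites matter. So over a time $2\tau$ the mean absolute change is $O(\tau/\ell)$. Together with \eqref{eq:obs} this gives the first claim.

Exchanging the occupation numbers of two sites at distance $O(\ell)$ is a product of $O(\ell)$ nearest neighbour exchanges, each of which preserves $\nu$. By lemma \ref{lem:dirichlet}(b) and \eqref{eq:D}, it changes $\mu$ in total variation by $O(\ell/\sqrt n)=o(1)$ on average. Hence, with $x=\lfloor\xi\rfloor$ and uniformly in $y\neq z$ of size $O(\ell)$,
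\[
\av{|\mu(\eta_{x+y}\eta_{x+z})-\mu(\eta_x\eta_{x+e_1})|}\to0 .
\]
Let $\eta^{(k)}$ be the mean of $\eta$ over $x+[-k,k]^d$. Expanding the square, we get $\limsup_n\av{\mu((\eta^{(k)}-\eta^\ell)^2)}\leq Ck^{-d}$. The same then holds with $u$ in place of $\eta^\ell$.

By lemma \ref{lem:dirichlet}(b), the marginal of $\mu$ on $x+[-k,k]^d$ is on average within $o(1)$ of a mixture of the measures $\nu(\,\cdot\mid\eta^{(k)}=a)$. By the equivalence of ensembles \cite[appendix 2]{KL}, the distance between $\nu(\,\cdot\mid\eta^{(k)}=a)$ and $\nu_a$ on a fixed box tends to zero as $k\to\infty$, uniformly in $a$. This gives the second claim.

\medskip

(b) Put $p_x=\mu(\eta_x)$ and $p=\sum_xp_x\Theta(\cdot-x)$. For neighbours $x,y$, exchanging the two sites shows that $|\sqrt{p_x}-\sqrt{p_y}|^2\leq C(\mathsf d_x+\mathsf d_y)$. Consider a unit cube with set of corners $B$, and let $x$ be the corner where $p_x$ is largest. On the cube, $|\nabla p|^2\leq Cp_x\mathsf d(B)$ and $p\geq p_x\Theta(\cdot-x)$. So the integral of $|\nabla p|^2p^{-1/2}$ over the cube is at most $C\mathsf d(B)$. The same holds for $N-p$.

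The function $(z,p)\mapsto|z|^2\sigma(p)^{-1/2}$ is jointly convex, and $u$ is an average of translates of such functions $p$ and a constant. Now use \eqref{eq:D}.

\medskip

(c) Put $K_z=\int_0^1K(\cdot-az)\dd a$. A jump from $x$ to $x+z$ changes $\eta^\ell$ by $-\dv(zK_z(\cdot-x))$. Therefore
\begin{equation}\label{eq:increment}
\eta^\ell(t')-\eta^\ell(t)=-\dv\Big(\int_t^{t'}(mX_1+X_2)\dd t''+\mathcal M(t')-\mathcal M(t)\Big),
\end{equation}
where $\mathcal M$ is a martingale whose predictable quadratic variation has rate $O(\ell^{-d})$, and
\begin{align*}
X_1&=\sum_xK(\xi-x)\,m\cdot j_x,\\
X_2&=\sum_xK(\xi-x)\big(j_x-m(m\cdot j_x)\big)+\sum_{x,z}z\,(K_z-K)(\xi-x)\,r(x,x+z,\eta).
\end{align*}
In $X_1$ we may replace $j_x$ by its average over a large fixed box. So (a) and the law of large numbers give $\|X_1-F(u)\|\to0$.

The components of $j-m(m\cdot j)$ lie in $\cC$. The coefficients $(K_z-K)(\xi-x)$ are $O(\ell^{-d-1})$, live on a box of side $O(\ell)$, and sum to zero over $x$. By averaging out one coordinate at a time, they can be written as the discrete divergence of a field of size $O(\ell^{-d})$ on that box. After a summation by parts, each component of $X_2$ is thus a bounded number of sums as in lemma \ref{lem:dirichlet}(d), with $|c_x|\leq C\ell^{-d}\mathbf 1_{\{|x-\xi|\leq C\ell\}}$. The same is true of $\ell\dv X_2$. Hence $\|\dv X_2\|\leq C\ell^{-2}$.

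Let $\ell'=n^{0.6}$, and let $\bar X_2$ be the average of $X_2(\xi+am)$ over $a\in[0,\ell']$. Its coefficients are $O(\ell^{1-d}/\ell')=O(1/n)$, so $\|\bar X_2\|^2\leq C/n$. Moreover
\[
\dv(\bar X_2-X_2)=\partial\int_0^{\ell'}(1-a/\ell')\dv X_2(\xi+am)\dd a,
\]
and the integral has norm $O(\ell'\ell^{-2})=o(1)$. So the drift in \eqref{eq:increment} has the form $-\partial F(u)+\partial\er+\dv J$, with the bounds stated in (c). A martingale increment over a time at most $\tau$, divided by $\tau$, has second moment $O(\tau^{-1}\ell^{-d})=O(1/n)$.

Finally, for $i\geq1$ write
\[
u_i-u_{i-1}=[u_i-\eta^\ell(i\tau)]+[\eta^\ell(i\tau)-\eta^\ell(i\tau-\tau)]-[u_{i-1}-\eta^\ell(i\tau-\tau)].
\]
By \eqref{eq:obs}, the first bracket is the average of $\E[\eta^\ell(t)-\eta^\ell(i\tau)\mid\cG_{i\tau}]$ over $t\in[i\tau,i\tau+\tau]$, up to an error $O(n^{-3})$ with zero spatial mean. That error is the divergence of a field whose root mean square is $O(n^{-2})$. The third bracket is similar.

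Insert \eqref{eq:increment} in the three brackets. The drift enters with total weights $\tau/2$, $\tau$ and $-\tau/2$. Conditional expectations do not increase second moments, and $F(u)$ changes by $o(1)$ in mean square over a time $2\tau$. This proves (c) for $t\geq\tau$. On $[0,\tau]$ take $\er=F(u)$ and $J=0$.
\end{proof}

\section{Proof of proposition \ref{prop:entropy}}\label{sec:entropy}

Write $B_k=[-k,k]^d\cap\Z^d$. Choose $R$ such that all jumps from $0$ end in $B_R$ and such that $r(0,y,\cdot)$, $h_i$ and $L_0^*1$ are supported in $B_R$. Let $R_1\geq R$ be a large integer, depending only on $R$ and $d$, which is fixed below. Put
\[
Q=B_{R_1+R+2},\qquad B=B_{R_1+R+3},\qquad D_x=\mathsf d(x+B).
\]
To a site $x$ we attach the values of the fields $u,w,V,\beta$ at $x+\zeta$, where $\zeta\in[0,1)^d$. We suppress this shift. For quantities indexed by sites, $\av\cdot$ contains $\int\mathrm d\zeta\sum_x$ in place of $\int\mathrm d\xi$. In this way lattice sums of the fields become integrals exactly.

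At each time, order the sites by decreasing $w$, breaking ties lexicographically. The level sets $\Lambda_c=\{x:w(x)>c\}$ are initial segments of this order. For a set $\Lambda$, let $\pi_{x,\Lambda}$ be the conditional law under $\mu$ of $\eta_{x+B}$ given $\eta_{\Lambda\setminus(x+B)}$. Define
\[
\vartheta_x=\max\big\{\mu\big(|\pi_{x,\Lambda}-\nu_{u(x)}|_{TV}\big):\ \Lambda\text{ an initial segment},\ \Lambda\not\supset x+B\big\}.
\]

\begin{Lem}\label{lem:theta}
$\av\vartheta\to0$.
\end{Lem}

\begin{proof}
Fix a large integer $l$ and then a large $k$. Call $x$ exceptional if some $y\in x+B$ is among the last $(l+1)|B|$ sites of $x+B_k$. Partition the torus into boxes with sides between $k/4$ and $k/2$. Such a $y$ is among the last $(l+1)|B|$ sites of its box. So the fraction of exceptional sites is at most $Clk^{-d}$.

Let $x$ be non-exceptional and let $\Lambda$ be as in the definition of $\vartheta_x$. Then $x+B_k$ contains $l$ disjoint sets of size $|B|$ that meet neither $\Lambda$ nor $x+B$. Identify each of them with $x+B$ by a bijection. Exchanging one of them with $x+B$ fixes $\eta_{\Lambda\setminus(x+B)}$, and it changes $\mu$ by at most $C_k\mathsf d(x+B_k)^{1/2}$ in total variation.

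Up to this error, $\pi_{x,\Lambda}$ is therefore the conditional mean of the empirical law of the $l$ patterns seen on these sets. Under $\nu_{u(x)}$ that empirical law is within $Cl^{-1/2}$ of $\nu_{u(x)}$ in mean. Passing from $\nu_{u(x)}$ to $\mu$ costs their distance on $x+B_k$. None of these bounds depends on $\Lambda$. By \eqref{eq:D} and proposition \ref{prop:u}(a), $\limsup\av\vartheta\leq C(lk^{-d}+l^{-1/2})$.
\end{proof}

Let $A_x$ be the set of predecessors of $x$ and put $\mathsf h_x=H_{A_x\cup\{x\}}(\mu)-H_{A_x}(\mu)$. This is the mean relative entropy of the law of $\eta_x$ given $\eta_{A_x}$. Taking $\Lambda=A_x$ and $\Lambda=\emptyset$ in the definition of $\vartheta_x$, we see that
\begin{equation}\label{eq:hx}
|\mathsf h_x-s(u(x))|+|\mu(\eta_x)-u(x)|\leq\omega(\vartheta_x).
\end{equation}
Consider
\[
\mathcal H(t)=\int_0^\infty H_{\Lambda_c}(\mu)\dd c+\sum_xV(x)\mu(\eta_x)=\sum_x\big(w(x)\mathsf h_x+V(x)\mu(\eta_x)\big).
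\]
It vanishes at times $0$ and $nT$. By predictability and \eqref{eq:info}, the expected sum of its jumps is at most $o(n^d)$. Between jumps it is continuous, and at each time it agrees with one of finitely many $C^1$ functions, one for each order. Hence it is locally Lipschitz there, and for almost every $t$
\begin{gather*}
\mathcal H'=\sum_x\big(\mathsf h_x\partial_tw(x)+\mu(\eta_x)\partial_tV(x)\big)+\mathcal D,\\
\mathcal D=\int_0^\infty\mu(L\log f_{\Lambda_c})\dd c+\sum_xV(x)\mu(L\eta_x).
\end{gather*}
The logarithms are finite, because between observations the support of $\mu$ is closed under the jumps of the process. By \eqref{eq:hx} and lemma \ref{lem:theta}, it remains to prove that
\begin{equation}\label{eq:goal}
\av{n^{-d}\mathcal D}\leq\av{q(u)\partial w+F(u)\partial V}+C\mathcal E+o(1/n).
\end{equation}

\subsection{The boundary of a level set}

Fix a level $c$. Put $\Lambda=\Lambda_c$ and $I(\xi)=\mathbf 1_{\{w(\xi)>c\}}$. Let $\cN$ be the set of sites $x$ such that $I$ is not constant on $x+B_{R+1}$. Let $\cN^+$ be the set of sites $x$ such that $I$ is not constant on the solid cube $x+[-R-4,R+4]^d$. The levels $c$ for which $x\in\cN^+$ form a set of measure at most $C(|\nabla w(x)|+M/n)$.

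Call $x\in\cN^+$ \emph{regular} if there are sites $x^+,x^-\in x+B_{R_1}$ with $x^++B_R\subset\Lambda$ and $(x^-+B_R)\cap\Lambda=\emptyset$. By Taylor's formula we can fix $R_1$, and then $C$, so that $x\in\cN^+$ is regular whenever $|\nabla w(x)|\geq CM/n$. So the levels for which $x$ is an irregular site of $\cN^+$ have measure at most $CM/n$.

A quantity $X(c,x)$, defined for $x\in\cN^+$, is \emph{negligible} if $\av{\int|X|\dd c}\leq C\mathcal E+o(1/n)$. By the two bounds just given, \eqref{eq:D}, lemma \ref{lem:theta} and Cauchy--Schwarz, the following are negligible:
\begin{enumerate}[(N1)]
\item $\omega\big(\vartheta_x+|u(x)-\rho^{\beta(x)}|+o(1)\big)\big(\sqrt{D_x}+|\nabla\beta(x)|\big)+CD_x+O(1/n)$;
\item $\omega(\vartheta_x+o(1))$, restricted to those $x$ that are irregular or have an irregular neighbour.
\end{enumerate}
The terms $o(1)$ and $O(1/n)$ may depend on $M$. We write $\approx$ and $\lesssim$ for relations that hold up to negligible terms, or up to their sums over $x$.

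Define
\[
\iota_x(\eta)=\log\frac{\mu(\eta_{\Lambda\cap(x+Q)}\mid\eta_{\Lambda\setminus(x+Q)})}{\nu^{\beta(x)}(\eta_{\Lambda\cap(x+Q)})},
\]
and for $h\in\cC$ supported in $x+Q$ put
\[
\cL_x(h)=\mu(h\,\iota_x)-\mu\big(\nu^{\beta(x)}(h\mid\eta_\Lambda)\big).
\]
If $\mu$ is replaced by $\nu_u$, with $u=u(x)$ and $\beta=\beta(x)$, this becomes
\[
\cL^{eq}_x(h)=(s'(u)-\beta)\sum_{y\in\Lambda}\Cov_{\nu_u}(h,\eta_y)-\nu_u\big(\nu^\beta(h\mid\eta_\Lambda)\big).
\]
We use this formula to define $\cL^{eq}_x$ for all local $h$. It is uniformly continuous in $(u,\beta)\in(0,N)\times[-\beta_0,\beta_0]$. Up to translation only finitely many $h$ will occur, so the following estimates are uniform.

\begin{Lem}\label{lem:L}
Let $x\in\cN^+$ with $\Lambda\not\supset x+B$, and let $h\in\cC$ be supported in $x+Q$.
\begin{enumerate}[(a)]
\item $|\cL_x(h)-\cL_x^{eq}(h)|\leq\omega(\vartheta_x)$.
\item If $h$ is supported in $\Lambda$ or in its complement, then $\cL_x(h)\approx0$.
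\item If $|y-x|=1$ and $h$ is also supported in $y+Q$, then $\cL_x(h)\approx\cL_y(h)$.
\item $\mu(L_x\iota_x)\lesssim\mu(\iota_xL_x^*1)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\pi=\pi_{x,\Lambda}$ and $p=(\mathrm d\pi/\mathrm d\nu)^{1/2}$. This is a random unit vector in the finite dimensional space $L^2(W^{x+B},\nu)$. Let $p^\beta$ be the corresponding vector for $\nu^\beta$. Put $\Lambda'=\Lambda\cap(x+B)$ and $\Lambda''=\Lambda'\setminus(x+Q)$. Then $\cL_x(h)=\mu(\mathfrak l(\beta(x),p))$, where
\[
\mathfrak l(\beta,p)=\pi\Big(h\log\frac{\pi(\eta_{\Lambda'})}{\pi(\eta_{\Lambda''})\,\nu^\beta(\eta_{\Lambda'\setminus\Lambda''})}\Big)-\pi\big(\nu^\beta(h\mid\eta_\Lambda)\big).
\]
We use this formula for all vectors $p$, with $\pi=p^2\nu$. Its only non-smooth terms are multiples of $p(a)^2\log\sum_{a'\in A}\nu(a')p(a')^2$ with $a\in A$. These are $C^1$, so $\mathfrak l$ is $C^1$. This gives (a).

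We have $\mathfrak l(\beta,p^\beta)=0$. The derivative at $\pi=\nu^\beta$ in a direction $\dot\pi$ is
\[
\dot\pi\big(\nu^\beta(h\mid\eta_{\Lambda'})-\nu^\beta(h\mid\eta_{\Lambda''})-\nu^\beta(h\mid\eta_\Lambda)\big)=0,
\]
since the middle term is $\nu^\beta(h)=0$. This holds for every $\beta$, so the derivative in $\beta$ vanishes there as well. On the unit ball, the full gradient of $\mathfrak l$ is therefore at most $\omega(|p-p^\beta|)$.

Put $\Pi=\Pi_{x+B}$ and suppose that $p=\Pi p$. Then the logarithm in $\mathfrak l$ depends only on the numbers of particles in $\Lambda'\setminus\Lambda''$ and in $\Lambda''$. In the situation of (b), $h$ has $\pi$-mean zero given these numbers, and the last term of $\mathfrak l$ is $\pi(h)=0$ or $\pi(\nu^\beta(h))=0$. So $\mathfrak l(\beta,\cdot)$ vanishes on the range of $\Pi$. Since $\Pi p^\beta=p^\beta$, we get for general $p$
\[
|\mathfrak l(\beta,p)|\leq|p-\Pi p|\;\omega(|p-p^\beta|).
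\]
Lemma \ref{lem:dirichlet}(b), for the set $\Lambda\cup(x+B)$, gives $\mu(|p-\Pi p|^2)\leq CD_x$. By Cauchy--Schwarz and Jensen, $\cL_x(h)$ is of type (N1). This is (b).

For (c), write $\cL_y(h)=\mu(\hat{\mathfrak l}(\beta(y),p))$, where $\hat{\mathfrak l}$ is defined with $y+Q\subset x+B$ in place of $x+Q$. By the gradient bound, replacing $\beta(y)$ by $\beta(x)$ costs a term of type (N1). For equal $\beta$, the difference of the two logarithms does not depend on the sites of $(x+Q)\cap(y+Q)$. So $\mathfrak l-\hat{\mathfrak l}$ vanishes on the range of $\Pi$, and we conclude as in (b).

For (d), we have
\[
\mu(L_x\iota_x)-\mu(\iota_xL_x^*1)=\sum_y\int r(x,y,\eta)\big(f(\eta)-f(\eta^{x,y})\big)\iota_x(\eta^{x,y})\,\nu(\mathrm d\eta).
\]
Use $a-a'=(\sqrt a-\sqrt{a'})^2+2\sqrt{a'}(\sqrt a-\sqrt{a'})$ and $\iota_x\leq C$. The right side is then at most $CD_x+C\sqrt{D_x}\,\mu(\iota_x^2)^{1/2}$. Finally, $\pi(\iota_x^2)$ is a continuous function of $(\beta,\pi)$ that vanishes at $\pi=\nu^\beta$. So this bound is of type (N1).
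\end{proof}

\subsection{Proof of \eqref{eq:goal}}

Let $N_\Lambda=\sum_{y\in\Lambda}\eta_y$. For $x\in\cN$ we use $L_x\log f_\Lambda=L_x\iota_x+\beta(x)L_xN_\Lambda$ and lemma \ref{lem:L}(d). If $x+B_R\subset\Lambda$, then $\log a\leq a-1$ gives $\mu(L_x\log f_\Lambda)\leq\mu(L_x^*1)$. If $x+B_R$ does not meet $\Lambda$, then $L_x\log f_\Lambda=0=\nu^\beta(L_x^*1)$. Together,
\[
\mu(L\log f_\Lambda)\lesssim\underbrace{\sum_{x\in\cN}\cL_x(L_x^*1)}_{\Sigma_1}+\underbrace{\sum_x\mu\big(\nu^{\beta(x)}(L_x^*1\mid\eta_\Lambda)\big)}_{\Sigma_2}+\underbrace{\sum_x\beta(x)\mu(L_xN_\Lambda)}_{\Sigma_3}.
\]
We integrate each sum over $c$. Below, $\simeq$ means that the two sides differ by at most $C\mathcal E+o(1/n)$.

\medskip

\emph{The first sum.} For regular $x$ and $|y-x|\leq1$ put
\[
X^i_x(y)=\cL_x(h_{i,y}-m_i\gamma_{x^-}),\qquad\Phi(x)=\cL_x(\gamma_{x^+}-\gamma_{x^-}).
\]
By lemmas \ref{lem:algebra}(b) and \ref{lem:L}(a), these are within $\omega(\vartheta_x)$ of
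\begin{equation}\label{eq:eqvalues}
\cL_x^{eq}(h_{i,y})+m_i\nu^\beta(\gamma)\qquad\text{and}\qquad q(u)-\beta F(u)+\nu^\beta(\gamma),
\end{equation}
respectively. For irregular $x\in\cN^+$, define $X^i_x(y)$ and $\Phi(x)$ by \eqref{eq:eqvalues}. Then
\begin{align*}
&\cL_x(L_x^*1)\approx\textstyle\sum_i\big(X^i_x(x+e_i)-X^i_x(x)\big)&&\text{if }x\in\cN,\\
&X^i_x(y)\approx X^i_y(y),\quad\Phi(x)\approx\Phi(y)&&\text{if $x,y\in\cN^+$ are neighbours},\\
&Y^i(x):=X^i_x(x)-m_iI(x)\Phi(x)\approx0&&\text{if $x\in\cN^+$, $I$ constant on }x+B_R.
\end{align*}
When the sites involved are regular, this follows from lemma \ref{lem:algebra} and lemma \ref{lem:L}(b),(c). Otherwise, note that the relations hold up to $o(1)$ for $\cL^{eq}$ and the values \eqref{eq:eqvalues}, so that the error is of type (N2). It follows that
\[
\Sigma_1\approx\sum_{x\in\cN}\sum_i\Big(Y^i(x+e_i)-Y^i(x)+m_i\big(I(x+e_i)-I(x)\big)\Phi(x)\Big).
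\]
A term $Y^i(y)$ survives the summation only if exactly one of $y$ and $y-e_i$ is in $\cN$. In that case $I$ is constant on $y+B_R$, so the term is negligible.

Put $\Phi=0$ outside $\cN^+$, and let $\Phi_c(\xi)=\sum_x\Phi(x)\Theta(\xi-x)$. Let $[\xi]$ be the site nearest to $\xi$. In the remaining sum we may replace $\Phi(x)$ by the mean of $\Phi_c$ over the face between the unit cubes centred at $x$ and $x+e_i$. By the divergence theorem the result is $-\int I([\xi])\,\partial\Phi_c\dd\xi$. Where $I([\xi])\neq I(\xi)$, all corners of the lattice cell of $\xi$ lie in $\cN^+$, so $\nabla\Phi_c$ is negligible there. Thus $\Sigma_1\approx-\int I\,\partial\Phi_c\dd\xi$.

An integration by parts gives
\[
-\int_0^\infty\!\!\int\mathbf 1_{\{w>c\}}\,\partial\Phi_c\dd\xi\dd c=\int\Phi_{w(\xi)}(\xi)\,\partial w(\xi)\dd\xi .
\]
If $\partial w(\xi)\neq0$, the corners of the cell of $\xi$ lie in $\cN^+$ at the level $c=w(\xi)$. Since $|\partial w|\leq M/n$, we may replace $\Phi$ by its value in \eqref{eq:eqvalues}. Hence
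\begin{equation}\label{eq:S1}
\av{n^{-d}\textstyle\int\Sigma_1\dd c}\simeq\av{\big(q(u)-\beta F(u)+\nu^\beta(\gamma)\big)\partial w}.
\end{equation}

\emph{The second sum.} Put $\hat h_i(x)=\nu^{\beta(x)}(h_i)$. By lemma \ref{lem:algebra}(a), and after adding a telescoping sum, $\Sigma_2$ is the sum over $x$ and $i$ of
\[
\mu\big(\nu^{\beta(x-e_i)}(h_{i,x}\mid\eta_\Lambda)-\nu^{\beta(x)}(h_{i,x}\mid\eta_\Lambda)\big)+\hat h_i(x)-\hat h_i(x-e_i).
\]
For $x\notin\cN$ this equals
\begin{equation}\label{eq:summand}
I(x)\big(\hat h_i(x)-\hat h_i(x-e_i)\big)+\partial_i\beta(x)\sum_y\big(I(x+y)-I(x)\big)\Cov_{\nu^{\beta(x)}}(h_i,\eta_y).
\end{equation}
For $x\in\cN$ we expand to first order in $\beta$. The function $\partial_\beta\nu^\beta(h_{i,x}\mid\eta_\Lambda)$ has $\nu^\beta$-mean $\sum_{y\notin\Lambda}\Cov_{\nu^\beta}(h_{i,x},\eta_y)$. Its $\mu$-mean differs from this by at most $C(\vartheta_x+|u-\rho^\beta|)$. So we again get \eqref{eq:summand}, up to a term of type (N1).

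Integration over $c$ replaces $I$ by $w$ in \eqref{eq:summand}. Summation by parts and Taylor's formula give, up to $O(n^{-3/2})$ per site,
\begin{align*}
\sum_xw(x)\big(\hat h_i(x)-\hat h_i(x-e_i)\big)&=-\sum_x\hat h_i\big(\partial_iw+\tfrac12\partial_i^2w\big)\\
&=\sum_x\big(-\hat h_i\partial_iw+\tfrac12\partial_i\hat h_i\,\partial_iw\big).
\end{align*}
By lemma \ref{lem:algebra}(b) we obtain
\begin{equation}\label{eq:S2}
\av{n^{-d}\textstyle\int\Sigma_2\dd c}\simeq\Big\langle-\nu^\beta(\gamma)\,\partial w+\sum_{i,k}\mathfrak b_{ik}\,\partial_i\beta\,\partial_kw\Big\rangle .
\end{equation}

\emph{The third sum.} Together with the last term of $\mathcal D$, the integral of $\Sigma_3$ is
\[
\Sigma_3'=\sum_{x,z}\mu(r(x,x+z,\cdot))\Big[\beta(x)\big(w(x+z)-w(x)\big)+V(x+z)-V(x)\Big].
\]
Put $U=\beta\nabla w+\nabla V$. Up to $O(n^{-3/2})$, the bracket equals
\[
z\cdot U(x)+\tfrac12z\cdot\big(U(x+z)-U(x)\big)-\tfrac12(z\cdot\nabla\beta)(z\cdot\nabla w).
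\]
By lemma \ref{lem:dirichlet}(c), the first term contributes $(m\cdot U)(F(u)+O(\vartheta_x))$ per site, with an error of at most $C|U|\sqrt{D_x}$. After a summation by parts, the second term contributes at most $C|U|\sqrt{D_x}$, because the difference of two translates of a local function lies in $\cC$. In the third term we replace $\mu$ by $\nu^\beta$, at the cost $C(\vartheta_x+|u-\rho^\beta|)|\nabla\beta||\nabla w|$. Therefore
\begin{equation}\label{eq:S3}
\av{n^{-d}\Sigma_3'}\simeq\Big\langle F(u)(\beta\,\partial w+\partial V)-\sum_{i,k}\mathfrak a_{ik}\,\partial_i\beta\,\partial_kw\Big\rangle .
\end{equation}

Add \eqref{eq:S1}, \eqref{eq:S2} and \eqref{eq:S3}. By lemma \ref{lem:algebra}(c), the two matrix terms together are at most $C|\nabla\beta\wedge\nabla w|$. This proves \eqref{eq:goal} and the proposition. \qed

\section{Proof of theorems \ref{the:hydro} and \ref{the:conv}}\label{sec:proof}

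\subsection{The choice of the weight}

Let $\varepsilon\in(0,1)$ and $\lambda=\varepsilon n$. Define
\[
GX(\xi)=\frac1{2\lambda}\int_\R e^{-|a|/\lambda}X(\xi+am)\dd a .
\]
The operator $\lambda\partial G$ is given by the same formula with an extra factor $\sgn a$, and $\lambda^2\partial^2G=G-1$. Let $S_\delta$ be the Gaussian convolution with Fourier multiplier $e^{-\delta^2n|k|^2}$, $k\in2\pi\Z^d/n$. Put
\[
\Gamma_\varepsilon=GS_{\varepsilon^2},\qquad v=\Gamma_\varepsilon u,\qquad g=\lambda\partial v,\qquad\kappa=\Gamma_\varepsilon F(u)-F(v).
\]
We always let $n\to\infty$ before $\varepsilon\to0$. In this section $C$, $c_0$ and $\omega$ do not depend on $\varepsilon$.

Put $J_1=\Gamma_\varepsilon J$ and $J_2=\lambda\partial\Gamma_\varepsilon J$. Proposition \ref{prop:u} and the bound $\|S_\delta X-X\|\leq\delta\sqrt n\|\nabla X\|$ give
\begin{equation}\label{eq:vg}
\begin{aligned}
\lambda\partial_tv&=-F'(v)g-\lambda\partial\kappa+\lambda\dv J_1+\er_1,\\
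\lambda\partial_tg&=F(u)-F(v)-\kappa+\lambda\dv J_2+\er_2,\\
\lambda\partial g&=v-u+\er_3,
\end{aligned}
\end{equation}
with $\|\er_i\|\leq C\varepsilon^2+o(1)$. Write
\begin{align*}
s(u|v)&=s(u)-s(v)-s'(v)(u-v),\\
q(u|v)&=q(u)-q(v)-s'(v)(F(u)-F(v)),
\end{align*}
and define $F(u|v)$ like $s(u|v)$. Let
\begin{align*}
\Delta(u,v)&=(u-v)\,q(u|v)-(F(u)-F(v))\,s(u|v)\\
&=\tfrac12\int_v^u\!\!\int_v^u(s'(a)-s'(a'))(F'(a)-F'(a'))\dd a\dd a' .
\end{align*}
The function $F$ is real analytic on $[0,N]$, convex and not affine. Hence $\Delta$ is continuous on $[0,N]^2$ and positive off the diagonal.

At a given point, let $\mathsf u$ be a value of $u$ sampled from the kernel of $\Gamma_\varepsilon$, let $\pm$ be the sign of the variable $a$, and write $\mathsf E$ for the mean over this sample. Then
\[
v=\mathsf E\mathsf u,\qquad g=\mathsf E[\pm\mathsf u],\qquad\kappa=\mathsf EF(\mathsf u|v),\qquad\lambda\partial\kappa=\mathsf E[\pm F(\mathsf u|v)].
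\]
Since the sign has mean zero,
\begin{equation}\label{eq:gk}
|g|\leq\min(v,\,N-v,\,\mathsf E|\mathsf u-v|),\qquad|\lambda\partial\kappa|\leq\kappa\leq C\sigma(v).
\end{equation}

Let $\theta$ be a smooth, strictly positive function on $[0,N]$ that is constant near both endpoints. Let $\psi''=\theta s''$ and $q_\psi'=\psi'F'$. Constants may now depend on $\psi$. Define
\begin{align*}
\Psi(u,v)&=\psi(v)+\psi'(v)(u-v)+\theta(v)s(u|v),\\
\Xi(u,v)&=q_\psi(v)+\psi'(v)(F(u)-F(v))+\theta(v)q(u|v).
\end{align*}
Their partial derivatives in $v$ are $\theta'(v)s(u|v)$ and $\theta'(v)q(u|v)$. With $\alpha=\psi'-\theta s'$ we have $\alpha'=-\theta's'$ and
\begin{equation}\label{eq:linear}
\Psi=\theta(v)s(u)+\alpha(v)u+\alpha_0(v),\qquad\Xi=\theta(v)q(u)+\alpha(v)F(u)+\alpha_1(v),
\end{equation}
where $\alpha,\alpha_0,\alpha_1$ are smooth and constant near the endpoints. Finally, for a large constant $A$, put
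\[
\chi=e^{Ag},\qquad E=(1-\chi)\psi(v)+\chi\Psi,\qquad P=(1-\chi)q_\psi(v)+\chi\Xi .
\]
We regard $E$ and $P$ as functions of $(u,v,g)$, and subscripts denote partial derivatives.

\begin{Lem}\label{lem:pointwise}
If $A$ is large enough, independently of $\varepsilon$ and $n$, then
\begin{multline*}
E_v\partial_tv+E_g\partial_tg+P_v\partial v+P_g\partial g+\partial\big[(1-\chi)\psi'(v)\kappa\big]\\
\leq-\frac{c_0}\lambda\Delta(u,v)+E_v\dv J_1+E_g\dv J_2+\frac C\lambda\sum_i|\er_i| .
\end{multline*}
\end{Lem}

\begin{proof}
We have
\begin{align*}
E_v&=(1-\chi)\psi'+\chi\theta's(u|v),&E_g&=A\chi(\Psi-\psi(v)),\\
P_v&=(1-\chi)\psi'F'+\chi\theta'q(u|v),&P_g&=A\chi(\Xi-q_\psi(v)).
\end{align*}
Multiply the left side by $\lambda$ and insert \eqref{eq:vg}. The coefficients of the $\er_i$ are $E_v$, $E_g$ and $P_g-A\chi\psi'\kappa$. They are bounded, by \eqref{eq:gk} and \eqref{eq:linear}, because $\psi'$ has only logarithmic singularities. The terms without $\er_i$ or $J_i$ add up to
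\begin{multline}\label{eq:identity}
(1-\chi)g\,\psi''(v)\kappa-A\chi\theta(v)\big[\Delta(u,v)+\kappa\,s(u|v)\big]\\
+\chi\theta'(v)\Big[\big(q(u|v)-F'(v)s(u|v)\big)g-s(u|v)\,\lambda\partial\kappa\Big].
\end{multline}
The first term is nonpositive. We show that the second term absorbs the third.

By analyticity, $F''$ is comparable on $[0,N]$ to a nonnegative polynomial. So its integral over an interval is at most $C$ times its integral over any subinterval of at least one eighth of the length. Let $\phi(a)$ be the integral of $F''$ over $[v-a,v+a]\cap[0,N]$, and let $z=|u-v|$. Since $s''\geq c_0$, we get
\[
\phi(a)\leq C\phi(a/2),\qquad F(u|v)\geq c_0z\phi(z),\qquad\Delta(u,v)\geq c_0z^3\phi(z).
\]
By \eqref{eq:gk}, $\mathsf E[\,|\mathsf u-v|\,;\,|\mathsf u-v|\geq|g|/2\,]\geq|g|/2$. Hence $\kappa\geq c_0|g|\phi(|g|)$, and so
\[
|g|\phi(z)\leq z\phi(z)+|g|\phi(|g|)\leq z\phi(z)+C\kappa .
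\]
Also $|q(u|v)-F'(v)s(u|v)|\leq\phi(z)s(u|v)$, and $s(u|v)\leq Cz^2$ when $\theta'(v)\neq0$. The third term of \eqref{eq:identity} is therefore at most $C\chi[\Delta+\kappa\,s(u|v)]$, with $C$ independent of $A$. Choose $A$ with $A\min\theta>C$, and note that $\chi\geq e^{-AN}$.
\end{proof}

\subsection{The entropy inequalities}

Any subsequence has a further subsequence along which the following hold. We work along it.
\begin{enumerate}[(i)]
\item The distribution of $(t/n,\xi/n,u)$ under $\av\cdot$ converges to $\mathrm dt\dd x\,\Upsilon_{t,x}(\mathrm da)$, where the $\Upsilon_{t,x}$ are probability measures on $[0,N]$.
\item The measures $I\mapsto n\av{|\nabla u|^2\mathbf 1_{\{t/n\in I\}}}$ on $[0,T]$ converge weakly to a finite measure $\varpi$.
\item For $X=\sqrt n\,\nabla u$ and for $X=\sqrt n\,J$,
\[
\lim_{\varepsilon\to0}\lim_n\|\lambda\partial\Gamma_\varepsilon X\|=0,\qquad\lim_{\varepsilon'\to0}\lim_{\varepsilon\to0}\lim_n\|(\Gamma_\varepsilon-\Gamma_{\varepsilon'})X\|=0 .
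\]
\end{enumerate}
To obtain (iii), decompose $\|X\|^2\leq C$ over the spatial frequencies $k$, and push this measure forward by $k\mapsto(a,b)=(n|m\cdot k|,\sqrt n|k|)$. Pass to a vague limit on $[0,\infty)^2$, which is a finite measure. The multiplier of $\Gamma_\varepsilon$ is $(1+\varepsilon^2a^2)^{-1}e^{-\varepsilon^4b^2}$, and that of $\lambda\partial\Gamma_\varepsilon$ has modulus $\varepsilon a$ times this. Both are bounded by $1$ and vanish at infinity. They tend pointwise to $1$ and to $0$ as $\varepsilon\to0$, so dominated convergence gives (iii).

Inside $\av\cdot$, a test function $\varphi$ and its derivatives are evaluated at $(t/n,\xi/n)$.

\begin{Lem}\label{lem:master}
We have $\lim_{\varepsilon\to0}\limsup_n(\|u-v\|+\|g\|)=0$. Moreover there is $\delta(\varepsilon)\to0$, depending on $\psi$, such that for all nonnegative $\varphi\in C_c^\infty((0,T)\times\T^d)$
\begin{equation}\label{eq:master}
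\limsup_n\Big\langle\frac{c_0}\varepsilon\varphi\,\Delta(u,v)-E\,\partial_t\varphi-\big(P+(1-\chi)\psi'(v)\kappa\big)\,m\cdot\nabla\varphi\Big\rangle\leq\|\varphi\|_\infty\,\delta(\varepsilon).
\end{equation}
\end{Lem}

\begin{proof}
Let $\bar\beta$ be a smooth function on $[0,N]$ that equals $s'$ on the support of $\theta'$. Apply proposition \ref{prop:entropy} with
\[
w=\varphi\chi\theta(v),\qquad V=\varphi\chi\alpha(v),\qquad\beta=\bar\beta(v).
\]
Its hypotheses hold with some $M=M(\varepsilon,\varphi)$, by the Gaussian smoothing and \eqref{eq:vg}. Since $\bar\beta\theta'+\alpha'=0$,
\[
\beta\nabla w+\nabla V=(\beta\theta+\alpha)\nabla(\varphi\chi),\qquad\nabla\beta\wedge\nabla w=\theta\,\nabla\beta\wedge\nabla(\varphi\chi),
\]
where the gradients are in $\xi$. Also $\rho^\beta=v$ wherever $\theta'(v)\neq0$. As $\|\nabla v\|\leq Cn^{-1/2}$, it follows that
\[
n\mathcal E\leq C\|\varphi\|_\infty\sqrt n\,\big(\|\nabla g\|+\|\omega(|u-v|)\nabla v\|\big)+o(1).
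\]
By \eqref{eq:linear}, $E-\chi\theta s(u)-\chi\alpha u$ and $P-\chi\theta q(u)-\chi\alpha F(u)$ are functions of $(v,g)$ only. Multiply them by $\varphi$, apply $\partial_t$ to the first and $\partial$ to the second, and add the results to the inequality of proposition \ref{prop:entropy}. The added terms have average zero. Lemma \ref{lem:pointwise} now shows that the left side of \eqref{eq:master} is at most the upper limit of
\begin{equation}\label{eq:remainder}
C\|\varphi\|_\infty\big(\varepsilon+\sqrt n\|\nabla g\|+\sqrt n\|\omega(|u-v|)\nabla v\|\big)+n\av{\varphi E_v\dv J_1+\varphi E_g\dv J_2}.
\end{equation}

By \eqref{eq:gk}, $(1-\chi)\psi''(v)$ is bounded. Also $|s'|+|\psi'|\leq C\sigma^{-1/4}$. Hence the spatial gradients of the fields $E_v$ and $E_g$ satisfy
\[
|\nabla E_v|+|\nabla E_g|\leq C\sigma(u)^{-1/4}|\nabla u|+C\sigma(v)^{-1/4}(|\nabla v|+|\nabla g|).
\]
Both $|\nabla v|$ and $|\nabla g|$ are at most $\Gamma_\varepsilon|\nabla u|$. Proposition \ref{prop:u}(b) and Jensen's inequality therefore give
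\begin{equation}\label{eq:gradE}
\|\nabla E_v\|+\|\nabla E_g\|\leq Cn^{-1/2}.
\end{equation}
After an integration by parts, \eqref{eq:remainder} is thus at most $C\|\varphi\|_\infty+o(1)$. So $\limsup_n\av{\varphi\Delta}\leq C_\varphi\varepsilon$ for every $\varphi$, which proves the claim about $\|u-v\|$. The claim about $g$ follows from $\|g\|^2=\av{v(S_{\varepsilon^2}u-v)}$.

We now return to \eqref{eq:remainder}. Since $|E_v|\leq C|g|^{3/4}+C|u-v|^2$, we also have $\lim_\varepsilon\limsup_n\|E_v\|=0$. By (iii) and \eqref{eq:gradE}, the terms with $\nabla g$ and $J_2$ vanish in the limit. For the other two, split $\Gamma_\varepsilon=(\Gamma_\varepsilon-\Gamma_{\varepsilon'})+\Gamma_{\varepsilon'}$. This gives
\begin{align*}
\sqrt n\|\omega(|u-v|)\nabla v\|&\leq C\|(\Gamma_\varepsilon-\Gamma_{\varepsilon'})\sqrt n\nabla u\|+C(\varepsilon')^{-2}\|\omega(|u-v|)\|,\\
n|\av{\varphi E_v\dv J_1}|&\leq C\|\varphi\|_\infty\big(\|(\Gamma_\varepsilon-\Gamma_{\varepsilon'})\sqrt nJ\|+(\varepsilon')^{-2}\|E_v\|\big)+o(1).
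\end{align*}
In the second line we integrated by parts in the first piece only. Let $n\to\infty$, then $\varepsilon\to0$, then $\varepsilon'\to0$, and use (iii).
\end{proof}

Drop the term with $\Delta$ in \eqref{eq:master} and let $\varepsilon\to0$. We obtain
\begin{equation}\label{eq:mv}
\int_0^T\!\!\int_{\T^d}\big(\Upsilon_{t,x}(\psi)\,\partial_t\varphi+\Upsilon_{t,x}(q_\psi)\,m\cdot\nabla\varphi\big)\dd x\dd t\geq0 .
\end{equation}
The affine part of $\psi$ is arbitrary. We may take for $\psi''$ a small multiple of $s''$ plus a smooth approximation of $2\delta_k$. Hence \eqref{eq:mv} holds for all the Kruzhkov pairs
\begin{equation}\label{eq:pairs}
\psi(a)=|a-k|,\qquad q_\psi(a)=\sgn(a-k)(F(a)-F(k)),\qquad k\in\R .
\end{equation}

\subsection{The initial condition}

The initial laws need not be in local equilibrium, so we must exclude an initial layer. For weak solutions in one dimension the corresponding problem is treated in \cite{CR}.

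\begin{Lem}\label{lem:initial}
$\displaystyle\lim_{t'\to0}\frac1{t'}\int_0^{t'}\!\!\int_{\T^d}\int|a-\rho_0(x)|\,\Upsilon_{t,x}(\mathrm da)\dd x\dd t=0$.
\end{Lem}

\begin{proof}
Let $\|\cdot\|_0$ be the root mean square over space and probability at a fixed time. Let $\Gamma$ be $GS_\delta$ or $\lambda\partial GS_\delta$, with $\delta>0$ fixed. Translation by a vector in $C_n(\varepsilon')$ changes the kernel of $\Gamma$ by an amount that tends to zero in $L^1$ as $\varepsilon'\to0$, uniformly in $n$. Since $\ell=o(\sqrt n)$, definition \ref{def:profile} and proposition \ref{prop:u}(a) give $\|\Gamma(u(0)-\rho_0(\cdot/n))\|_0\to0$. Integrating proposition \ref{prop:u}(c) in time, we get uniformly in $t\leq T$
\begin{equation}\label{eq:shorttime}
\|\Gamma(u(nt)-\rho_0(\cdot/n))\|_0\leq C\big(t/\varepsilon+\sqrt t/\delta\big)+o(1).
\end{equation}
Furthermore $\|(GS_\delta-1)\rho_0(\cdot/n)\|_0$ and $\|\lambda\partial GS_\delta\rho_0(\cdot/n)\|_0$ have limits as $n\to\infty$ that do not depend on $\delta$ and tend to zero with $\varepsilon$.

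Take $\psi=s$. Then $\theta=1$ and $|E-s(u)|\leq C|g|$. By \eqref{eq:mv}, the bounded function $\mathfrak h(t)=\int\Upsilon_{t,x}(s)\dd x$ has a nonincreasing version. Fix a small $t_0$. In \eqref{eq:master} choose $\varphi=\varphi(t)$ that increases from $0$ to $1$ within $(0,\varepsilon^5]$, equals $1$ on $[\varepsilon^5,t_0]$, and decreases to $0$ on $[t_0,2t_0]$.

Then $\lim_\varepsilon\limsup_n\av{|\varphi'g|}=0$. On the increasing part this follows from \eqref{eq:shorttime} with $\delta=\varepsilon^2$, and on the decreasing part from lemma \ref{lem:master}. Therefore
\[
\limsup_{\varepsilon\to0}\limsup_n\frac{c_0}\varepsilon\av{\Delta(u,v)\mathbf 1_{\{\varepsilon^5\leq t/n\leq\varepsilon\}}}\leq\mathfrak h(0+)-\mathfrak h(2t_0).
\]
Since $t_0$ is arbitrary, the left side is zero.

Put $\hat v=GS_{\sqrt\varepsilon}u$. By (ii),
\[
\limsup_n\frac1\varepsilon\av{|v-\hat v|^2\mathbf 1_{\{\varepsilon^5\leq t/n\leq\varepsilon\}}}\leq C\varpi((0,\varepsilon]),
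\]
which tends to zero with $\varepsilon$. Fix $b\in(0,1)$. The last two displays show that the mean of $|u-\hat v|$ over the times $t/n\in[0,b\varepsilon]$ tends to zero as $n\to\infty$ and then $\varepsilon\to0$. By \eqref{eq:shorttime} with $\delta=\sqrt\varepsilon$, the mean of $|\hat v-\rho_0(\cdot/n)|$ over these times is at most $C\sqrt b$ in the same limit. So the upper limit in the lemma is at most $C\sqrt b$, for every $b$.
\end{proof}

We use DiPerna's uniqueness theorem \cite{DiPerna}, in the form for bounded data given in \cite{EGH}. It is stated there on $\R^d$ and applies here by periodic extension.

\begin{The}\label{the:diperna}
Let $\Upsilon_{t,x}$ be a measurable family of probability measures on $[0,N]$. Suppose that for all pairs \eqref{eq:pairs} and all nonnegative $\varphi\in C_c^\infty([0,T)\times\T^d)$, the left side of \eqref{eq:mv} is at least $-\int\psi(\rho_0(x))\varphi(0,x)\dd x$. Then $\Upsilon_{t,x}=\delta_{\rho(t,x)}$ almost everywhere, where $\rho$ is the entropy solution of \eqref{eq:pde}.
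\end{The}

\begin{proof}[Proof of theorem \ref{the:hydro}]
Take $T>t$. By approximation, \eqref{eq:mv} applies to the product of a test function on $[0,T)\times\T^d$ with the time cutoff $\min(\cdot/t',1)$. Letting $t'\to0$ and using lemma \ref{lem:initial}, we get the hypothesis of theorem \ref{the:diperna}. The subsequence was arbitrary, so
\begin{equation}\label{eq:strong}
\|u-\rho(\cdot/n,\cdot/n)\|\to0 .
\end{equation}

For smooth $\varphi$, the time derivative of $n^{-d}\sum_x\varphi(x/n)\E\eta_x$ is $O(1/n)$. With \eqref{eq:strong} and the continuity of $\rho$ in time, this shows that $x\mapsto\E\eta_{\lfloor nx\rfloor}(nt_n)$ converges weakly to $\rho(t,\cdot)$.

Let $H_n(t')$ be $n^{-d}$ times the relative entropy of the law of $\eta(nt')$. It is nonincreasing. By convexity it is at most $n^{-d}\E H(\mu_{nt'})=n^{-d}\E\sum_x\mathsf h_x$, where we use the lexicographic order. Average over $t'\in[t-2\delta,t-\delta]$, use \eqref{eq:hx}, lemma \ref{lem:theta} and \eqref{eq:strong}, and let $\delta\to0$. This gives $\limsup H_n(t_n)\leq\int s(\rho(t,x))\dd x$.

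Let $\hat\rho:\T^d\to(0,N)$ be smooth, and let $\hat\nu$ be the product measure whose marginal at $x$ is that of $\nu_{\hat\rho(x/n)}$. The relative entropy of the law of $\eta(nt_n)$ with respect to $\hat\nu$, divided by $n^d$, equals
\begin{equation}\label{eq:relent}
H_n(t_n)-\int s(\rho(t,x))\dd x+\int s(\rho(t,x)|\hat\rho(x))\dd x+o(1).
\end{equation}
By truncating and mollifying $\rho(t,\cdot)$ we can make the last integral, and the $L^1$ distance between $\hat\rho$ and $\rho(t,\cdot)$, as small as we like. Since \eqref{eq:relent} is nonnegative, the second claim follows.

Under $\hat\nu$, the average in the theorem deviates from its mean by more than $\delta$ with probability at most $2e^{-c_0\delta^2n^d}$, where $c_0$ does not depend on $\hat\rho$. By the entropy inequality, the probability of this event for $\eta(nt_n)$ has upper limit at most $(c_0\delta^2)^{-1}\int s(\rho|\hat\rho)\dd x$. This proves the first claim.
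\end{proof}

\begin{proof}[Proof of theorem \ref{the:conv}]
By the ergodic decomposition we may assume that $\mu$ is ergodic with density $\rho$. Start the process on the torus from the restriction of $\eta\sim\mu$ to $[0,n)^d$. By the mean ergodic theorem these laws have the constant profile $\rho$.

Given $t$, take $n=\lceil at\rceil$ with $a$ a large constant. Couple the processes on the torus and on $\Z^d$ through the same Poisson clocks. The rates are bounded and of finite range. So for large $a$, the probability that the two processes differ at time $t$ at a given site of $[n/4,3n/4]^d$ tends to zero, uniformly in the site.

Apply theorem \ref{the:hydro} with $t_n\to1/a$ and with $\varphi$ of integral one supported in $(1/4,3/4)^d$. By translation invariance of the process on $\Z^d$, we get $\E h(\eta(t))\to\nu_\rho(h)$ for every local $h$.
\end{proof}

\section{An example and two counterexamples}\label{sec:examples}

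In this section $W=\{0,1\}$. We use that, along any coordinate line,
\begin{equation}\label{eq:telescope}
(\eta_1-\eta_0)(\eta_{-1}+\eta_2)=(\eta_{-1}\eta_1-\eta_0\eta_2)+(\eta_1\eta_2-\eta_{-1}\eta_0)
\end{equation}
is a sum of differences of translates.

\medskip

\emph{A non-attractive system.} Let $p_1,\dots,p_d>0$ and $-\frac14\leq a\leq\frac12$. Put
\[
r(x,x+e_i,\eta)=p_i\,\eta_x(1-\eta_{x+e_i})\big(1+a(\eta_{x-e_i}+\eta_{x+2e_i})\big),
\]
and let all other rates vanish. By \eqref{eq:telescope} the Bernoulli measures are stationary. The mean current is $(p_1,\dots,p_d)$ times the concave function $\rho(1-\rho)(1+2a\rho)$. So both theorems apply.

For $a\neq0$ the system is not attractive. Attractiveness would require $Lh(\delta_0)\leq Lh(\delta_0+\delta_{2e_1})$ both for $h=\eta_0$ and for $h=\eta_{e_1}$. The first fails if $a>0$, and the second fails if $a<0$.

\medskip

\emph{Convexity is needed.} Let particles perform symmetric simple exclusion in the directions $e_2,\dots,e_d$. Across the bond $(x,x+e_1)$, with $k=\eta_{x-e_1}+\eta_{x+2e_1}$, let them jump to the right at rate $(2k-1)_+$ and to the left at rate $\mathbf 1_{\{k=0\}}$. The two rates differ by $2k-1$, so by \eqref{eq:telescope} assumptions \ref{ass:range}--\ref{ass:prod} hold. The mean current is $\rho(1-\rho)(4\rho-1)e_1$.

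Start with the slab $0\leq x_1<n/2$ full and the rest empty. No jump is possible at the left face of the slab, so that face stays in place for a time of order $n$. But the current is negative at density $1/8$, so a standing jump from density $0$ to density $1$ violates the entropy inequality for $|\rho-1/8|$.

\medskip

\emph{The scale $\sqrt n$ is sharp.} Take exclusion that is totally asymmetric in the direction $e_1$ and symmetric in the other directions. Start from layers orthogonal to $e_2$ that are alternately full and empty, of width $l_n$ with $\sqrt n\ll l_n\ll n$. Averages over tubes of radius much larger than $l_n$ converge to $1/2$.

The law of the process is invariant under translation by $e_1$, so $\E\eta_x(t)$ solves the discrete heat equation. At time $nt$, all but a vanishing fraction of the sites therefore still have their initial value. The spatial average of $\eta_x(1-\eta_{x+e_1})$ tends to $0$, whereas its mean under $\nu_{1/2}$ is $1/4$.

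\end{document}
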